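\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\F}{\mathrm{F}}

\newtheorem{thi}{Theorem}
\newtheorem{cori}[thi]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title{Finiteness properties of congruence groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $I$ be a commutative ring without unit. We prove that the congruence groups $GL_n(I)$ are of type $\F_k$ for all large $n$ if and only if $I$ is a finitely generated ring and the groups $K_1,\dots,K_k$ of $\Z\ltimes I$ are finitely generated. The kernel of $SL_n(\Z[t_1,\dots,t_r])\to SL_n(\Z)$, and in fact every finitely generated normal subgroup of $SL_n(\Z[t_1,\dots,t_r])$, has a classifying space with finite $k$-skeleton once $n$ is large compared with $k$ and $r$. The proof shows that the first obstruction to finiteness carries a trivial action. For this we embed the unipotent radical of a parabolic subgroup in a metabelian group of type $\F_k$.
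\end{abstract}

\noindent{\em Keywords:} congruence groups, finiteness properties, algebraic $K$-theory, metabelian groups, stable range.

\smallskip
\noindent{\em MSC 2020:} 20H05, 20F65, 20J05, 19D55.

\tableofcontents

\section*{Introduction}

If $I$ is an ideal of a ring $R$, the congruence group
$$GL_n(R,I)={\rm Ker}\,\big(GL_n(R)\to GL_n(R/I)\big)$$
depends only on the ring without unit $I$, and is also written $GL_n(I)$. Suslin and Wodzicki \cite{SW} and Suslin \cite{Sus} related the homology of these groups to excision in algebraic $K$-theory, and Suslin described it stably in the first degree where excision fails. Djament \cite{Dja} treated all degrees.

\begin{thi}[Djament]\label{thdja}
For every ring without unit $I$ and every $d$, the groups $H_d(GL_n(I);\Z)$ form a weakly polynomial functor of degree at most $2d$.
\end{thi}

This theorem controls the way the homology varies with $n$. It leaves open the most basic questions about the groups themselves: are they finitely presented, and do they have classifying spaces with finite skeleta? When $R/I$ is infinite, $GL_n(R,I)$ has in general infinite index in $GL_n(R)$, and such properties do not descend from the ambient group. The first example is the kernel of $SL_n(\Z[t])\to SL_n(\Z)$, a linear counterpart of the groups $IA_n$ and of the Torelli groups.

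We answer these questions, for large $n$, for all ideals of commutative rings. Recall that a group is {\em of type $\F_k$} if it has a classifying space with finite $k$-skeleton. Type $\F_1$ means finitely generated, and type $\F_2$ means finitely presented. Let $E_n(R,I)$ be the relative elementary group, and put
$$N(k,r)=k(k+1)^r+k^2+4k+r.$$

\begin{thi}\label{thmain}
Let $k,r\geq1$. Let $R$ be a commutative ring generated by $r$ elements and $I$ an ideal such that the additive group of $R/I$ is finitely generated. For $n\geq N(k,r)$, the following are equivalent:
\begin{enumerate}
\item[(i)] $GL_n(R,I)$ is of type $\F_k$;
\item[(ii)] $H_i(GL_n(R,I);\Z)$ is finitely generated for $i\leq k$;
\item[(iii)] $K_i(R)$ is finitely generated for $1\leq i\leq k$.
\end{enumerate}
The same holds for $E_n(R,I)$, with $2\leq i\leq k$ in {\rm (iii)}.
\end{thi}

The hypotheses on $R$ and $I$ lose nothing, as the intrinsic form of the theorem shows.

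\begin{cori}\label{cornu}
Let $I$ be any commutative ring without unit and $k\geq1$. The groups $GL_n(I)$ are of type $\F_k$ for all large $n$ if and only if $I$ is finitely generated as a ring and $K_i(\Z\ltimes I)$ is finitely generated for $1\leq i\leq k$.
\end{cori}

Condition (iii) holds for every $k$ when $R$ is a polynomial or Laurent polynomial ring over a ring of algebraic integers \cite{Q1,Q2}. Bass's conjecture predicts it for all regular $R$. For example, {\em the kernel of $SL_n(\Z[t])\to SL_n(\Z)$ is finitely presented for $n\geq19$, and of type $\F_k$ for $n\geq 2k^2+5k+1$.} Since the bound $N(k,r)$ does not depend on $I$, we also obtain a dichotomy for normal subgroups.

\begin{cori}\label{cornormal}
Let $R$ be an integral domain generated by $r\geq1$ elements, with $K_1(R),\dots,K_k(R)$ finitely generated, for instance $R=\Z[t_1,\dots,t_r]$. For $n\geq N(k,r)$, every finitely generated normal subgroup of $SL_n(R)$ is of type $\F_k$. A non-central normal subgroup of level $I$ is finitely generated if and only if the additive group of $R/I$ is.
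\end{cori}

Our strategy is an induction on $k$. A group $\Gamma$ of type $\F_{k-1}$ receives a $(k-1)$-connected map $Y\to B\Gamma$ from a finite complex, and $\pi_k(B\Gamma,Y)$ is the obstruction to type $\F_k$. For a congruence group, this obstruction comes from congruence groups of smaller rank. We show that elementary matrices act trivially on these classes once finitely many cells have been added to $Y$. The obstruction is then an ordinary homology group, and $K$-theory decides whether it is finitely generated.

The difficulty is that the unipotent radical of a parabolic subgroup is usually not finitely generated, so the classical triviality arguments give no control on the number of cells. We remedy this by adjoining to the radical a free abelian group of matrices congruent to the identity, chosen so that the result is of type $\F_k$.

\paragraph*{Relation to earlier results}
For rings of $S$-integers, nonzero ideals have finite index, and the finiteness properties are known from Borel--Serre \cite{BS} and Bux--K\"ohl--Witzel \cite{BKW}. For rings of higher dimension, Rehmann--Soul\'e \cite{RS} and Krsti\'c--McCool \cite{KM} gave finite presentations of Steinberg groups, which bear on the case $I=R$, $k=2$. Theorem~\ref{thmain} includes $I=R$, but its subject is ideals of infinite index. We know of no earlier finite presentability result for the kernel of $SL_n(\Z[t])\to SL_n(\Z)$. Bux, Mohammadi and Wortman \cite{BMW} proved that $SL_n(\Z[t])$ is not of type ${\rm FP}_{n-1}$. The same then holds for this kernel, so $n$ has to grow with $k$.

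Theorem~\ref{thdja} and the representation stability theorems of \cite{CMNR,GL} concern homology with constant coefficients, and we do not use them. Gaifullin \cite{Gai} recently proved that the homology of Torelli groups is finitely generated in a stable range. Like him, we pass from coinvariants to the whole homology group, but by a different argument.

The use of triangular subgroups to trivialize an action is due to Suslin and Wodzicki, and is developed in the triangular extensions of \cite{Dja}. For $k=2$ our argument resembles the classical proof that $K_2$ is central. The metabelian groups of \S\,\ref{smeta} belong to a line of work that includes Baumslag \cite{Bau}, Bux \cite{Bux} and Kochloukova--da Silva \cite{KS}. The equation that defines our units is a variant of one in \cite{BMW}, changed so that all leading coefficients are $\pm1$.

\paragraph*{Plan of the article}
Section~\ref{s1} proves a general criterion under which finite generation of $H_k$ implies type $\F_k$. Section~\ref{s2} constructs the metabelian groups, checks the criterion for congruence groups, and proves the results above. Appendix~\ref{aa} lists what remains open. Appendix~\ref{ab} proves the homotopical form of a connectivity theorem of Charney.

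\subsubsection*{Conventions and notation}

Homology has integer coefficients, and $BG$ is the realization of the nerve of $G$. We write $c_g$ for conjugation by $g$. A map is {\em $q$-connected} if its homotopy fibres are $(q-1)$-connected.

A space is {\em $k$-finite} if it is homotopy equivalent to a CW complex with finite $k$-skeleton. The target of a $k$-connected map from a $k$-finite space is $k$-finite, and so is a finite homotopy colimit of $k$-finite spaces. The same therefore holds for the total space of a fibration with $k$-finite fibre over a finite complex, and for the realization of a simplicial space with $k$-finite terms. Groups of type $\F_k$ are closed under extensions.

Put $[n]=\{1,\dots,n\}$. The group $E_n(I)$ is generated by the elementary matrices $e_{ij}(a)$ with $a\in I$, and $E_n(R,I)$ is its normal closure in $E_n(R)$. For $S\subset[n]$, the groups $GL_S(R,I)$ and $E_S(R,I)$ are the corresponding groups on the coordinates in $S$.

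\section{A formal framework for finiteness}\label{s1}

Throughout this section $k\geq2$ is fixed.

\subsection{Models}

\begin{defi}
A {\em complex over} a group $G$ is a finite connected pointed CW complex $Y$ with a pointed map $Y\to BG$. We put
$$\Omega(Y)={\rm Ker}\,\big(\pi_{k-1}(Y)\to\pi_{k-1}(BG)\big)\simeq\pi_k(BG,Y).$$
We call $Y$ a {\em model} of $G$ if $Y\to BG$ is $(k-1)$-connected. Maps over $G$ are pointed maps that commute with the structure maps up to pointed homotopy.
\end{defi}

The group $\pi_1(Y)$ acts on $\Omega(Y)$, by conjugation when $k=2$. A group has a model exactly when it is of type $\F_{k-1}$. If $Y$ is a model and $\Omega(Y)$ is generated by finitely many $\pi_1(Y)$-orbits, then attaching finitely many $k$-cells shows that $G$ is of type $\F_k$.

\begin{lm}\label{lretr}
Let $Y$ be a model of $G$ and $Z\subset BG$ a finite subcomplex containing its image. There is a model $Y'$, obtained from $Y$ by attaching finitely many $k$-cells, such that the surjection $\Omega(Y)\to\Omega(Y')$ kills the kernel of $\Omega(Y)\to\pi_{k-1}(Z)$.
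\end{lm}

\begin{proof}
Using a mapping cylinder, regard $Y$ as a subcomplex of $Z$. As $Y\to BG$ is $(k-1)$-connected, there is a retraction $\rho:Y\cup Z^{(k-1)}\to Y$ over $G$. For each $k$-cell of $Z$ outside $Y$, attach a $k$-cell to $Y$ along the composite of its attaching map with $\rho$. These composites are null-homotopic in $BG$, so we obtain a model $Y'$. The inclusion $Y\to Y'$ factors through $Y\cup Z^{(k)}$, which has the same $\pi_{k-1}$ as $Z$.
\end{proof}

\subsection{Triangular pairs}

\begin{defi}
Let $f_0,f_1:G\to G'$ be homomorphisms.
\begin{enumerate}
\item We write $f_0\sim f_1$ if, for every complex $Y$ over $G$, the two induced maps $\Omega(Y)\to\pi_{k-1}(Z)$ are equal for some finite subcomplex $Z\subset BG'$ containing both images of $Y$.
\item We call $(f_0,f_1)$ a {\em triangular pair} if there are a surjection $H\to G$ whose kernel is of type $\F_k$, two sections $\sigma_0,\sigma_1:G\to H$, and a homomorphism $f:H\to G'$ with $f_i=f\sigma_i$.
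\end{enumerate}
\end{defi}

Clearly $\sim$ is an equivalence relation, and it is preserved by composition with any homomorphism $G'\to G''$.

\begin{lm}\label{ltri}
Let $(f_0,f_1)$ be a triangular pair. Then $f_0\sim f_1$. If $G$ is of type $\F_{k-1}$, the map $(f_1)_*-(f_0)_*:H_k(G)\to H_k(G')$ has finitely generated image.
\end{lm}

\begin{proof}
It suffices to treat $\sigma_0$ and $\sigma_1$. Let $W$ be the kernel of $H\to G$. For a complex $Y$ over $G$, let $\widehat Y$ be the homotopy pullback of $Y\to BG\leftarrow BH$. The maps $\widehat Y\to BH$ and $Y\to BG$ have the same homotopy fibre. Since $\pi_k(BH)=\pi_k(BG)=0$, the projection $\widehat Y\to Y$ induces an isomorphism
$${\rm Ker}\,\big(\pi_{k-1}(\widehat Y)\to\pi_{k-1}(BH)\big)\xrightarrow{\ \simeq\ }\Omega(Y).$$
Each $\sigma_i$ gives a section $Y\to\widehat Y$, which induces the inverse of this isomorphism. So the two sections agree on $\Omega(Y)$.

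The space $\widehat Y$ fibres over $Y$ with fibre $BW$, so we may replace it by a complex with finite $k$-skeleton. A finite subcomplex containing this skeleton and both images of $Y$ has the same $\pi_{k-1}$ as $\widehat Y$. Take $Z\subset BH$ large enough to contain its image and the homotopies involved. This proves $\sigma_0\sim\sigma_1$.

The map $(\sigma_1)_*-(\sigma_0)_*$ lands in the kernel of $H_k(H)\to H_k(G)$. That kernel is filtered by subquotients of the groups $H_p(G;H_q(W))$ with $p+q=k$ and $q\geq1$. They are finitely generated, because $H_q(W)$ is finitely generated and $p\leq k-1$.
\end{proof}

\subsection{Generating families}

\begin{defi}
A finite family $(G_a)$ of subgroups of $G$, all of type $\F_{k-1}$, is {\em generating} if the following holds. For any models $Y_a$ of the $G_a$, there are a model $Y$ of $G$ and maps $Y_a\to Y$ over $G$ such that $\Omega(Y)$ is generated by the $\pi_1(Y)$-translates of the images of the $\Omega(Y_a)$.
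\end{defi}

If $(G_a)$ is generating in $G$ and each $G_a$ has a generating family $(G_{ab})_b$, then $(G_{ab})_{a,b}$ is generating in $G$.

\begin{lm}\label{lgen}
Let $G$ act on a $(k-1)$-connected simplicial complex $X$. Suppose that the simplices of dimension at most $k$ form finitely many orbits, and that their stabilizers fix them pointwise and are of type $\F_{k-1}$. Then the stabilizers $G_a$ of representatives of the orbits of vertices form a generating family.
\end{lm}

\begin{proof}
The Borel construction of $X^{(k)}$ has a $k$-connected map to $BG$. Choose a $K(G_\sigma,1)$ for each orbit of simplices $\sigma$. By the rebuilding lemma \cite[\S\,6.1]{Geo}, the Borel construction is equivalent to a complex $X'$ with one cell of dimension $p+q$ for each orbit of $p$-simplices $\sigma$ and each $q$-cell of $K(G_\sigma,1)$. The complexes chosen for the vertices are subcomplexes of $X'$.

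For $p\geq1$, choose $K(G_\sigma,1)$ with finite $(k-1)$-skeleton. For a vertex, build $K(G_a,1)$ from $Y_a$ by attaching $k$-cells along elements of $\Omega(Y_a)$, and then cells of higher dimension. Let $Y\subset X'$ consist of the $Y_a$ and of the cells of dimension at most $k$ with $p\geq1$. It contains the $(k-1)$-skeleton, so it is a finite subcomplex and a model of $G$. We recover $X'$ from $Y$ by attaching $k$-cells along elements of the $\Omega(Y_a)$, and then cells of higher dimension. This gives the required generators of $\Omega(Y)$.

Finally, $\pi_1(Y)\to G$ is onto. So the base points can be joined by paths that make each $Y_a\to Y$ a map over $G$.
\end{proof}

\subsection{The fundamental criterion}

\begin{thm}\label{thcrit}
Let $\Gamma$ be a normal subgroup of a finitely generated group $G$, with a generating family $(\Gamma_a)$ and inclusions $\iota_a:\Gamma_a\to\Gamma$. Suppose that, for each $a$, the group $G$ is generated by elements $g$ such that $(\iota_a,c_g\iota_a)$ is a triangular pair. Then:
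\begin{enumerate}
\item $\Gamma$ is of type $\F_k$ if and only if $H_k(\Gamma)$ is finitely generated;
\item the projection $H_k(\Gamma)\to H_k(\Gamma)_G$ onto the coinvariants has finitely generated kernel.
\end{enumerate}
\end{thm}

\begin{proof}
The elements $g$ with $c_g\iota_a\sim\iota_a$ form a subgroup of $G$. By Lemma~\ref{ltri} it is all of $G$, so it contains $\Gamma$.

Choose models $Y_a$, and a model $Y$ of $\Gamma$ as in the definition of a generating family. Let $\gamma\in\pi_1(Y)$ have image $g\in\Gamma$. The map $Bc_g$ is freely homotopic to the identity of $B\Gamma$, and the base point traces a loop representing $g$. Hence, in any sufficiently large finite subcomplex $Z\subset B\Gamma$, we have $(c_g)_*\omega=\gamma\cdot\omega$ for all $\omega$ coming from $\pi_{k-1}(Y_a)$. Since $c_g\iota_a\sim\iota_a$, after enlarging $Z$ we also have $(c_g)_*\omega=\omega$ for all $\omega$ coming from $\Omega(Y_a)$.

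One finite complex $Z$ serves for all $a$ and for a finite generating set of $\pi_1(Y)$. By Lemma~\ref{lretr}, after attaching finitely many $k$-cells to $Y$, the group $\pi_1(Y)$ fixes the images of all the $\Omega(Y_a)$. These images then generate $\Omega(Y)$, and $\pi_1(Y)$ acts trivially on it. The relative Hurewicz theorem gives
$$\Omega(Y)\simeq H_k(B\Gamma,Y).$$
As $Y$ is finite, the map $H_k(\Gamma)\to H_k(B\Gamma,Y)$ has finitely generated kernel and cokernel. So if $H_k(\Gamma)$ is finitely generated, then so is $\Omega(Y)$, and $\Gamma$ is of type $\F_k$. The converse is clear.

For the second assertion, let $M_a$ be the image of $H_k(\Gamma_a)$ in $H_k(\Gamma)$. The images of the groups $H_k(B\Gamma_a,Y_a)$ generate $H_k(B\Gamma,Y)$, and the $Y_a$ are finite. Hence $H_k(\Gamma)/\sum_aM_a$ is finitely generated. The identity $gh-1=g(h-1)+(g-1)$ shows that the elements $g$ with $(g-1)M_a$ finitely generated form a subgroup, and by Lemma~\ref{ltri} it is $G$. Thus $(g-1)H_k(\Gamma)$ is finitely generated for every $g\in G$. The kernel in question is the sum of these groups over a finite generating set of $G$.
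\end{proof}

\section{The case of congruence groups}\label{s2}

\subsection{Stable range and finite generation}\label{srec}

Let $R$ be a commutative noetherian ring of Krull dimension $\delta$, let $I$ be an ideal, and let $n\geq\max(3,\delta+2)$. We use the following classical results.
\begin{enumerate}
\item[(a)] The group $E_n(R,I)$ is normal in $GL_n(R)$. It acts transitively on the unimodular vectors congruent modulo $I$ to a given standard basis vector. The map $GL_n(R,I)/E_n(R,I)\to K_1(R,I)$ is an isomorphism \cite[Ch.~V]{Bass}, \cite{Vas}. The sequence $K_2(R/I)\to K_1(R,I)\to K_1(R)$ is exact.
\item[(b)] We have $E_n(R,I^2)\subset E_n(I)$ \cite{Tits}.
\item[(c)] A subgroup $H\subset GL_n(R)$ normalized by $E_n(R)$ has a {\em level}: an ideal $J$ such that $H$ contains $E_n(R,J)$ and consists of matrices that are scalar modulo $J$ \cite[Ch.~V, \S\,4]{Bass}.
\item[(d)] For $i\leq k$ and $n\geq2k+\delta+2$, the maps $H_i(E_n(R))\to H_i(E(R))$ and $H_i(GL_n(R))\to H_i(GL(R))$ are isomorphisms \cite{vdK}.
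\end{enumerate}
The space $BE(R)^+$ is simply connected, and $BGL(R)^+\simeq BK_1(R)\times BE(R)^+$. By Serre's theory, (d) therefore gives:
\begin{enumerate}
\item[(e)] For $n\geq2k+\delta+2$, the groups $H_i(E_n(R))$ with $i\leq k$ are all finitely generated if and only if $K_2(R),\dots,K_k(R)$ are. The same holds for $GL_n(R)$ and $K_1(R),\dots,K_k(R)$.
\end{enumerate}

\begin{lm}\label{larith}
Let $A$ be a commutative ring with finitely generated additive group. Then $A^\times$, $K_1(A)$ and $K_2(A)$ are finitely generated. For $n\geq3$, every group between $E_n(A)$ and $GL_n(A)$ is of type $\F_k$ for all $k$.
\end{lm}

\begin{proof}
Let $m>0$ kill the torsion subgroup $A_{\rm tors}$. Then $mA$ embeds in $A/A_{\rm tors}$. So $SL_n(A)$ has a subgroup of finite index in common with the arithmetic group $SL_n(A/A_{\rm tors})$, and it is of type $\F_k$ for all $k$ \cite{BS}.

The group $SK_1(A)$ is finite. Indeed, it is unchanged on factoring out the nilradical, and a reduced $A$ is a product of finite fields and of an order in a product of number fields. For such an order, apply (b) to the conductor, and use the finiteness of the relative groups $SK_1$ of rings of integers \cite{BMS}. Thus $E_n(A)$ has finite index in $SL_n(A)$.

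The group $A^\times$ is finitely generated by Dirichlet's theorem, hence so is $K_1(A)$. The assertion on intermediate groups follows by extension, and the one on $K_2(A)$ follows from (e).
\end{proof}

{\em From now on, unless stated otherwise, $R$ and $I$ are as in Theorem~\ref{thmain}.} In particular $\delta\leq r+1$. Let $t_1,\dots,t_r$ generate $R$. Each $t_i$ is integral over $\Z$ modulo $I$, so $f_i(t_i)\in I$ for some monic polynomial $f_i\in\Z[X]$. Put
$$P=\Z[x_1,\dots,x_r],\qquad P_+=(x_1,\dots,x_r).$$
The homomorphism $P\to R$ sending $x_i$ to $f_i(t_i)$ maps $P_+$ into $I$. It makes $R$, and hence $I$, a finitely generated $P$-module.

\begin{lm}\label{lfg}
Let $n\geq r+3$.
\begin{enumerate}
\item The group $Q=E_n(R)/E_n(R,I)$ is an extension of $E_n(R/I)$ by a finitely generated abelian group. In particular it is of type $\F_k$ for all $k$.
\item The groups $E_n(R,I)$ and $E_n(R)$ are finitely generated.
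\end{enumerate}
\end{lm}

\begin{proof}
By (a), the kernel of $Q\to E_n(R/I)$ embeds in the kernel of $K_1(R,I)\to K_1(R)$. The latter is a quotient of $K_2(R/I)$. The first assertion now follows from Lemma~\ref{larith}.

The formula $e_{ij}(xa)=[e_{il}(x),e_{lj}(a)]$ shows that $E_n(I)$ is generated by the $e_{ij}(y)$, where $y$ runs over the $f_l(t_l)$ and a finite set of $P$-module generators of $I$. By (b), it remains to see that $E_n(R,I)/E_n(R,I^2)$ is finitely generated. The map $g\mapsto g-1$ sends this group to the finitely generated abelian group $M_n(I/I^2)$. Its kernel is finitely generated by the first assertion applied to $I^2$. Taking $I=R$ gives the statement for $E_n(R)$.
\end{proof}

\subsection{Metabelian groups of type $\F_k$}\label{smeta}

The aim of this subsection is the following result. It is essential that the matrices be congruent to the identity, and that their size not depend on $V$.

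\begin{thm}\label{thmeta}
Let $k,r\geq1$ and $c=(k+1)^r$. There are a free abelian group $T$ of finite rank and a homomorphism $T\to GL_c(P,P_+)$ such that $V^c\rtimes T$ is of type $\F_k$ for every finitely generated $P$-module $V$.
\end{thm}

Put $s=k+1$ and
$$\mathcal O=\Z[x][\alpha]\Big/\Big(\prod_{j=1}^s(\alpha-x^j)-1\Big).$$
This ring is free over $\Z[x]$, with basis $1,\alpha,\dots,\alpha^{s-1}$. For $D\in\Z^s$ write $|D|=\sum_jD_j$, and let $\varepsilon_1,\dots,\varepsilon_s$ be the standard basis of $\Z^s$.

\begin{lm}\label{lrr}
There are a subgroup $\Lambda\subset\mathcal O^\times$ of elements congruent to $1$ modulo $x\mathcal O$, an isomorphism $d$ from $\Lambda$ onto a subgroup of finite index of $\{D\in\Z^s:|D|=0\}$, and additive subgroups $L(D)\subset\mathcal O$ for $D\in\Z^s$, with union $\mathcal O$, such that:
\begin{enumerate}
\item $L(D)\cap L(D')=L(\min(D,D'))$, and $\lambda L(D)=L(D+d(\lambda))$ for $\lambda\in\Lambda$;
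\item each $L(D)$ is free abelian of finite rank, and $L(D)=0$ when $|D|$ is sufficiently negative;
\item when $|D|$ is sufficiently large, there is a surjection $L(D)\to\Z^s$ whose $j$-th coordinate has kernel $L(D-\varepsilon_j)$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $\mathcal K=\Z((x^{-1}))$. The degree of a series is its largest exponent, and a series with leading coefficient $\pm1$ is invertible. For each $j$, the map
$$y\longmapsto\prod_{l\neq j}(x^j-x^l+y)^{-1}$$
is a contraction of the complete group $x^{-1}\Z[[x^{-1}]]$. If $y_j$ is its fixed point, then $\alpha_j=x^j+y_j$ is a root of the equation defining $\mathcal O$. The differences $\alpha_j-\alpha_l$ have leading coefficient $\pm1$. So the Vandermonde matrix of the $\alpha_j$ is invertible over $\mathcal K$, and evaluation at these roots gives an isomorphism
$$\mathcal O\otimes_{\Z[x]}\mathcal K\simeq\mathcal K^s.$$
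Let $d_j(b)$ be the degree of the $j$-th component of $b$. Put $d=(d_1,\dots,d_s)$ and
$$L(D)=\{b\in\mathcal O:\ d_j(b)\leq D_j\text{ for all }j\}.$$

The elements $u_l=\alpha-x^l$ have product $1$, so they are units, and all their components have leading coefficient $\pm1$. We have $d_j(u_l)=\max(j,l)$ for $j\neq l$, and $\sum_ld_j(u_l)=0$. The matrix $(d_j(u_l))$ is thus minus the Laplacian of a complete graph with positive weights. It is symmetric of rank $s-1$, and its columns have sum zero. The group $\langle u_1,\dots,u_s\rangle$ is generated by $s-1$ elements, so $d$ embeds it with finite index in $\{|D|=0\}$.

In $\mathcal O/x\mathcal O=\Z[\alpha]/(\alpha^s-1)$, every $u_l$ becomes $\alpha$. We may therefore take $\Lambda=\langle u_1^s,\dots,u_s^s\rangle$. The first assertion is then clear.

Let $C$ bound the degrees of the entries of the Vandermonde matrix and of its inverse. If $b=\sum b_i\alpha^i$ lies in $L(D)$, then $\deg b_i\leq\max_jD_j+C$. So $L(D)$ has finite rank, and it vanishes if all $D_j<-C$.

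Any $y\in\mathcal K^s$ can be written $\sum b_i\alpha^i$ with $b_i\in\mathcal K$. Replacing the $b_i$ by their polynomial parts gives $b\in\mathcal O$ such that all components of $y-b$ have degree at most $C$. Consider the map $L(D)\to\Z^s$ whose $j$-th coordinate is the coefficient of $x^{D_j}$ in the $j$-th component. By what precedes, it is onto if all $D_j>C$.

Finally, after translation by an element of $d(\Lambda)$, all coordinates of $D$ lie within a fixed distance of $|D|/s$. Multiplication by an element of $\Lambda$ changes the above coefficients only by signs. The second and third assertions follow.
\end{proof}

\begin{lm}\label{lstep}
Let a group $\pi$ act on a torsion-free abelian group $M$. Suppose that $M^a\rtimes\pi$ is of type $\F_k$ for all $a\geq0$. Then $(M\otimes\mathcal O)\rtimes(\pi\times\Lambda)$ is of type $\F_k$.
\end{lm}

\begin{proof}
Put $M(D)=M\otimes L(D)$. As $M$ is flat, these are subgroups of $M\otimes\mathcal O$, and they intersect as the $L(D)$ do. The group $\pi\times\Lambda$ preserves the subcomplexes
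$$X_e=\bigcup_{|D|\leq e}BM(D)\ \subset\ B(M\otimes\mathcal O),$$
which exhaust $B(M\otimes\mathcal O)$. We obtain $X_e$ from $X_{e-1}$ by attaching $BM(D)$ along
$$\partial_D=\bigcup_{j=1}^sBM(D-\varepsilon_j),$$
for each $D$ with $|D|=e$.

For large $e$, Lemma~\ref{lrr} gives a fibration $BM(D)\to(BM)^s$. The subspace $\partial_D$ is the preimage of the subcomplex of $(BM)^s$ where some coordinate is the base point. All cells outside that subcomplex have dimension at least $s=k+1$. Hence $\partial_D\to BM(D)$ is $k$-connected. It follows that $X_e\to B(M\otimes\mathcal O)$ is $k$-connected for large $e$.

It now suffices to show that the Borel construction of $X_e$ for $\pi\times\Lambda$ is $k$-finite for every $e$. For very negative $e$, the space $X_e$ is a point, and we get $B(\pi\times\Lambda)$, which is $k$-finite. The group $\Lambda$ acts freely on $\{|D|=e\}$ with finitely many orbits. So the passage from $e-1$ to $e$ is a homotopy pushout along finitely many pairs $(BM(D),\partial_D)_{h\pi}$. Both members of such a pair are finite homotopy colimits of spaces $B(M(D')\rtimes\pi)$. These are $k$-finite, because $M(D')\simeq M^a$ as a $\pi$-module for some $a$.
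\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmeta}]
Put $T=\Lambda^r$. The ring $\mathcal O^{\otimes r}$ is a free $P$-module of rank $c$, on which $T$ acts by matrices in $GL_c(P,P_+)$. Starting from $M=\Z$ and $\pi=1$, apply Lemma~\ref{lstep} $r$ times, each time to all powers of the module obtained so far. We find that $(\mathcal O^{\otimes r})^a\rtimes T$ is of type $\F_k$ for every $a$. This is the theorem for free $V$.

In general, since $P$ is noetherian, the Dold--Kan correspondence gives a simplicial resolution $V_\bullet\to V$ by finitely generated free $P$-modules. Then $B(V^c\rtimes T)$ is equivalent to the realization of the simplicial space $B(V_\bullet^c\rtimes T)$, whose terms are $k$-finite.
\end{proof}

\subsection{Checking the criterion}

Fix $k\geq2$, put $c=(k+1)^r$, and let $n\geq N(k,r)$. Write $\Gamma_S=E_S(R,I)$ and $\Gamma_n=E_n(R,I)$. The formula for $N$ gives
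\begin{equation}\label{eqN}
n-c-k\geq N(k-1,r)\geq r+3,\qquad n-c\geq4k+\delta+1.
\end{equation}

\begin{pr}\label{pgen}
Suppose that $\Gamma_m$ is of type $\F_{k-1}$ for all $m\geq N(k-1,r)$. Then the subgroups $\Gamma_S$ with $|S|=n-c$ form a generating family of $\Gamma_n$.
\end{pr}

\begin{proof}
Let $n-c<m\leq n$. The group $\Gamma_m$ acts on the complex $\Sc_m$ of Appendix~\ref{ab}, which is $(k-1)$-connected by Theorem~\ref{thconn} and \eqref{eqN}. By Lemma~\ref{lorb}, the orbits of simplices of dimension at most $k$ correspond to the nonempty subsets $J\subset[m]$ with $|J|\leq k+1$, and the stabilizers are the $\Gamma_{[m]\setminus J}$. These are of type $\F_{k-1}$ by \eqref{eqN}. Lemma~\ref{lgen} shows that the $\Gamma_{[m]\setminus\{j\}}$ form a generating family of $\Gamma_m$. Apply this $c$ times.
\end{proof}

\begin{pr}\label{ptri}
Let $|S|=n-c$, and let $\iota:\Gamma_S\to\Gamma_n$ be the inclusion. Then $E_n(R)$ is generated by elements $g$ such that $(\iota,c_g\iota)$ is a triangular pair.
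\end{pr}

\begin{proof}
Write matrices in blocks, with the $c$ indices outside $S$ first. Let $V=I^S$, a finitely generated $P$-module. We view $V^c$ as the group of $c\times|S|$ matrices with entries in $I$. The group $T$ of Theorem~\ref{thmeta} acts on it on the left, and $\Gamma_S$ acts on the right. Let $H$ be the group of symbols
$$\begin{pmatrix}\lambda&v\\0&\gamma\end{pmatrix},\qquad\lambda\in T,\quad v\in V^c,\quad\gamma\in\Gamma_S,$$
multiplied as block matrices. The projection $H\to\Gamma_S$ has kernel $V^c\rtimes T$, which is of type $\F_k$.

There is an evident homomorphism $f:H\to GL_n(R,I)$. Since $K_1(P)=K_1(\Z)$ and $P\to\Z$ splits, we have $K_1(P,P_+)=0$. So $T$ has trivial image in $K_1(R,I)$, and by (a) the image of $f$ lies in $\Gamma_n$.

Let $w$ be any $c\times|S|$ matrix with entries in $R$, and put $g=\left(\begin{smallmatrix}1&w\\0&1\end{smallmatrix}\right)$. For $\gamma\in\Gamma_S$,
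$$g\begin{pmatrix}1&0\\0&\gamma\end{pmatrix}g^{-1}=\begin{pmatrix}1&w(\gamma-1)\\0&\gamma\end{pmatrix},$$
and $w(\gamma-1)$ has entries in $I$. Thus $\iota$ and $c_g\iota$ are the composites of $f$ with two sections of $H\to\Gamma_S$.

Inverse transposition gives the same conclusion for the lower triangular block matrices. Together, these two families of matrices contain every $e_{ij}(a)$ with $a\in R$ and exactly one of $i,j$ in $S$. Their commutators give all other elementary matrices.
\end{proof}

\subsection{Finiteness of congruence groups}

\begin{proof}[Proof of Theorem~\ref{thmain}]
The implication (i)$\Rightarrow$(ii) holds for any group.

Assume (ii) for $\Gamma_n=E_n(R,I)$, and consider the Lyndon--Hochschild--Serre spectral sequence
\begin{equation}\label{eqlhs}
E^2_{p,q}=H_p(Q;H_q(\Gamma_n))\Longrightarrow H_{p+q}(E_n(R)).
\end{equation}
By Lemma~\ref{lfg}, $E^2_{p,q}$ is finitely generated whenever $H_q(\Gamma_n)$ is. So $H_i(E_n(R))$ is finitely generated for $i\leq k$, and (e) gives (iii). The same argument applies to $GL_n(R,I)$, because the quotient $GL_n(R)/GL_n(R,I)$ lies between $E_n(R/I)$ and $GL_n(R/I)$ and so is covered by Lemma~\ref{larith}.

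We prove (iii)$\Rightarrow$(i) for $E_n(R,I)$ by induction on $k$. The case $k=1$ is Lemma~\ref{lfg}. Let $k\geq2$, and suppose that $K_2(R),\dots,K_k(R)$ are finitely generated. By induction, $\Gamma_m$ is of type $\F_{k-1}$ for all $m\geq N(k-1,r)$. Propositions~\ref{pgen} and~\ref{ptri} then show that Theorem~\ref{thcrit} applies to $\Gamma=\Gamma_n$ and $G=E_n(R)$.

In \eqref{eqlhs}, all terms with $q<k$ are finitely generated, and so is $H_k(E_n(R))$ by (e). Hence $E^2_{0,k}=H_k(\Gamma_n)_{E_n(R)}$ is finitely generated. By the second assertion of Theorem~\ref{thcrit}, $H_k(\Gamma_n)$ is finitely generated. By the first, $\Gamma_n$ is of type $\F_k$.

If $K_1(R)$ is finitely generated as well, then so is $K_1(R,I)$, by (a) and Lemma~\ref{larith}. The group $GL_n(R,I)$ is an extension of $K_1(R,I)$ by $E_n(R,I)$, so it is of type $\F_k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cornu}]
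Suppose that $GL_n(I)$ is finitely generated for some $n\geq2$. Let $I'$ be the subring of $I$ generated by the entries of $g-1$, where $g$ runs over a finite symmetric generating set. Then $g-1$ has entries in $I'$ for every $g\in GL_n(I)$. Taking $g=e_{12}(a)$ gives $I'=I$.

So on both sides of the equivalence $I$ is a finitely generated ring, and we may apply Theorem~\ref{thmain} to $R=\Z\ltimes I$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cornormal}]
Let $H$ be normal in $SL_n(R)$, and let $I$ be its level, now an arbitrary ideal. If $H$ is central, it is finite. Otherwise $I\neq0$. Put $H_0=H\cap GL_n(R,I)$. Then $H/H_0$ is a group of $n$-th roots of unity in $R/I$.

Suppose that $R/I$ is additively finitely generated. Then $H/H_0$ is finite by Lemma~\ref{larith}, and $H_0/E_n(R,I)$ is a subgroup of the finitely generated abelian group $K_1(R,I)$. By Theorem~\ref{thmain}, $H$ is of type $\F_k$.

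Conversely, suppose that $H$ is finitely generated. Then $H/H_0$ is finite, so $H_0$ is finitely generated. Its image in $M_n(I/I^2)$ contains a copy of $I/I^2$, which is therefore a finitely generated abelian group. Let $J\supset I$ be the annihilator of $I/I^2$. The ring $R/J$ embeds in ${\rm End}_\Z(I/I^2)$, so it is additively finitely generated.

If $a\in J$, then $aI\subset I^2$, and the determinant trick gives $(a^m-y)I=0$ for some $m$ and some $y\in I$. As $R$ is a domain and $I\neq0$, we get $a^m\in I$. Thus $J/I$ is nilpotent, and $R/I$ has a finite filtration whose quotients are finitely generated $R/J$-modules. So $R/I$ is additively finitely generated.
\end{proof}

\appendix

\section{Open questions}\label{aa}

We make no claim that $N(k,r)$ is close to optimal. Its main term comes from the $(k+1)^r$ coordinates that Theorem~\ref{thmeta} requires at each step of the induction. Does Theorem~\ref{thmain} hold in a range linear in $k$ and in the dimension of $R$?

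Theorem~\ref{thdja} also holds for non-commutative rings and for unitary congruence groups, which we have not treated. Section~\ref{s1} is general enough for both. The main missing ingredient is an analogue of Theorem~\ref{thmeta}, for rings with a small centre in the first case and for two-step nilpotent radicals in the second.

\section{Complexes of congruent frames}\label{ab}

Here $R$ is a commutative noetherian ring of dimension $\delta$, and $I$ is any ideal. Congruences are taken modulo $I$, and $(e_j)$ is the standard basis of $R^n$.

The vertices of $\Sc_n$ are the triples $(j,v,\varphi)$, where $j\in[n]$ is called the {\em colour}, $v\in R^n$ and $\varphi\in(R^n)^*$ satisfy $v\equiv e_j$ and $\varphi\equiv e_j^*$, and $\varphi(v)=1$. Vertices $(j_a,v_a,\varphi_a)$ span a simplex if their colours are distinct and $\varphi_a(v_b)=0$ for $a\neq b$.

Charney \cite{Ch} proved that this complex is highly acyclic. For finite presentations we also need simple connectivity, so we give a proof of connectivity with a cruder bound. It follows the methods of van der Kallen \cite{vdK} and Hatcher--Wahl \cite{HW}.

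\begin{thm}\label{thconn}
For $k\geq1$ and $n\geq4k+\delta+1$, the complex $\Sc_n$ is $(k-1)$-connected.
\end{thm}

\begin{lm}\label{lorb}
Let $J\subset[n]$ with $n-|J|\geq\max(3,\delta+2)$. Then $E_n(R,I)$ acts transitively on the simplices with set of colours $J$. The stabilizer of the standard simplex $\{(j,e_j,e_j^*)\}_{j\in J}$ is $E_{[n]\setminus J}(R,I)$, and it fixes this simplex pointwise.
\end{lm}

\begin{proof}
By (a) of \S\,\ref{srec}, we can move a vertex $(j,v,\varphi)$ so that $v=e_j$. Matrices $e_{jl}(a)$ with $a\in I$ then move $\varphi$ to $e_j^*$. The other vertices now live on the coordinates $[n]\setminus\{j\}$, and we continue by induction. The action preserves colours, and the stabilizer is $E_n(R,I)\cap GL_{[n]\setminus J}(R,I)$. By (a), this group is $E_{[n]\setminus J}(R,I)$.
\end{proof}

Let $\U_n$ be the complex whose vertices are the pairs $(j,v)$ with $v\equiv e_j$ unimodular. Vertices span a simplex if their colours are distinct and their vectors form a basis of a direct summand. Let $L\subset[n]$, and let $\sigma$ be a simplex, possibly empty, with $|\sigma|$ vertices. We write $\U(L,\sigma)$ for the part of the link of $\sigma$ spanned by the vertices with colour in $L$ and vector in $R^L$.

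\begin{lm}\label{lclear}
Suppose that $|L|\geq|\sigma|+\delta+1$ and that $j\in L$ is not a colour of $\sigma$. Then some $g\in GL_n(R,I)$ preserves $R^L$ and makes the $j$-th coordinate of every vector of $g\sigma$ zero.
\end{lm}

\begin{proof}
We use the stable form of the Forster--Swan theorem \cite[Theorem~B]{EE}. Suppose that a module can be generated by $p$ elements, and that $b_1,\dots,b_m,b$ generate it, with $m\geq p+\delta$. Then it is generated by $b_1+a_1b,\dots,b_m+a_mb$ for suitable $a_l\in R$.

Put $p=|\sigma|$, and let $\rho_1,\dots,\rho_n\in R^p$ be the rows of the matrix whose columns are the vectors of $\sigma$. They generate $R^p$, and the rows other than $\rho_j$ generate it modulo $I$. So the cyclic module $R^p/\langle\rho_l:l\neq j\rangle$ equals $I$ times itself, and it is generated by $y\rho_j$ for some $y\in I$.

Apply the theorem to the module $R^p/\langle\rho_l:l\notin L\rangle$, with generators $\rho_l$ for $l\in L\setminus\{j\}$ and $b=y\rho_j$. After row operations $e_{lj}(a)$ with $l\in L$ and $a\in I$, the rows other than $\rho_j$ generate $R^p$. Since $\rho_j\in IR^p$, row operations $e_{jl}(a)$ with $a\in I$ then make $\rho_j$ zero. All these operations preserve $R^L$.
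\end{proof}

\begin{lm}\label{lU}
If $|L|\geq|\sigma|+2q+\delta+3$, then $\U(L,\sigma)$ is $q$-connected.
\end{lm}

\begin{proof}
We argue by induction on $q\geq-1$. By Lemma~\ref{lclear}, we may assume that the vectors of $\sigma$ have $j$-th coordinate zero, for some $j\in L$ that is not a colour of $\sigma$. Then $(j,e_j)$ is a vertex of $\U(L,\sigma)$, which settles the case $q=-1$. Its star contains the full subcomplex $X_0=\U(L\setminus\{j\},\sigma)$.

Let $\beta$ be a nonempty simplex of $\U(L,\sigma)$ with no vertex in $X_0$. Its link meets $X_0$ in $\U(L\setminus\{j\},\sigma\cup\beta)$, which is $(q-|\beta|)$-connected by induction. We obtain $\U(L,\sigma)$ from $X_0$ by attaching, in order of increasing $|\beta|$, the contractible joins $\beta*\U(L\setminus\{j\},\sigma\cup\beta)$. Each is attached along $\partial\beta*\U(L\setminus\{j\},\sigma\cup\beta)$, which is $(q-1)$-connected. So the inclusion $X_0\to\U(L,\sigma)$ is $q$-connected. It is also null-homotopic, and the lemma follows.
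\end{proof}

\begin{proof}[Proof of Theorem~\ref{thconn}]
A complex is {\em weakly Cohen--Macaulay of dimension $d$} if it is $(d-1)$-connected and the link of each $p$-simplex is $(d-p-2)$-connected. By Lemma~\ref{lU}, $\U_m$ has this property whenever $m\geq2d+\delta+1$.

Let $\pi:\Sc_n\to\U_n$ forget the linear forms. It is injective on each simplex. It is also surjective. Indeed, if the $\varphi'_b$ are dual to the vectors $v_b$ of a simplex with colours $j_b$, then the forms
$$\varphi_a=e_{j_a}^*+\sum_b\big(\delta_{ab}-e_{j_a}^*(v_b)\big)\varphi'_b$$
are dual to them and satisfy the congruences. Over a given simplex of $\U_n$, the forms $\varphi_a$ can be chosen independently of one another. So $\Sc_n$ is a {\em join complex} over $\U_n$ in the sense of \cite[Definition~3.2]{HW}.

By \cite[Theorem~3.6]{HW}, a join complex $\pi:Y\to X$ is $(d/2-1)$-connected under two conditions: $X$ is weakly Cohen--Macaulay of dimension $d$, and for each $p$-simplex of $Y$ the image under $\pi$ of its link is weakly Cohen--Macaulay of dimension $d-p-2$.

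Take $d=2k$. The first condition holds because $n\geq4k+\delta+1$. The second is vacuous for $p>d-2$. For $p\leq d-2$, Lemma~\ref{lorb} identifies the link with $\Sc_{n-p-1}$ and its image with $\U_{n-p-1}$, and we have $n-p-1\geq2(d-p-2)+\delta+1$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Bass} H. Bass, {\em Algebraic $K$-theory}, Benjamin, 1968.
\bibitem{BMS} H. Bass, J. Milnor, J.-P. Serre, Solution of the congruence subgroup problem for $SL_n$ ($n\geq3$) and $Sp_{2n}$ ($n\geq2$), {\em Publ. Math. IH\'ES} 33 (1967).
\bibitem{Bau} G. Baumslag, Subgroups of finitely presented metabelian groups, {\em J. Austral. Math. Soc.} 16 (1973).
\bibitem{BS} A. Borel, J.-P. Serre, Corners and arithmetic groups, {\em Comment. Math. Helv.} 48 (1973).
\bibitem{Bux} K.-U. Bux, Finiteness properties of soluble arithmetic groups over global function fields, {\em Geom. Topol.} 8 (2004).
\bibitem{BKW} K.-U. Bux, R. K\"ohl, S. Witzel, Higher finiteness properties of reductive arithmetic groups in positive characteristic: the rank theorem, {\em Ann. of Math.} 177 (2013).
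\bibitem{BMW} K.-U. Bux, A. Mohammadi, K. Wortman, $SL_n(\Z[t])$ is not $FP_{n-1}$, {\em Comment. Math. Helv.} 85 (2010); arXiv:0801.1332.
\bibitem{Ch} R. Charney, On the problem of homology stability for congruence subgroups, {\em Comm. Algebra} 12 (1984).
\bibitem{CMNR} T. Church, J. Miller, R. Nagpal, J. Reinhold, Linear and quadratic ranges in representation stability, {\em Adv. Math.} 333 (2018).
\bibitem{Dja} A. Djament, De l'homologie stable des groupes de congruence, arXiv:1707.07944.
\bibitem{EE} D. Eisenbud, E. G. Evans, Generating modules efficiently: theorems from algebraic $K$-theory, {\em J. Algebra} 27 (1973).
\bibitem{Gai} A. A. Gaifullin, Finite generation, algebraicity, and representation stability for homology of Torelli groups, arXiv:2606.13517.
\bibitem{GL} W. L. Gan, L. Li, Linear stable range for homology of congruence subgroups via FI-modules, {\em Selecta Math.} 25 (2019); arXiv:1712.00890.
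\bibitem{Geo} R. Geoghegan, {\em Topological methods in group theory}, Springer, 2008.
\bibitem{HW} A. Hatcher, N. Wahl, Stabilization for mapping class groups of 3-manifolds, {\em Duke Math. J.} 155 (2010).
\bibitem{vdK} W. van der Kallen, Homology stability for linear groups, {\em Invent. Math.} 60 (1980).
\bibitem{KS} D. H. Kochloukova, F. S. M. da Silva, Embedding homological properties of metabelian discrete groups: the general case, {\em J. Group Theory} 10 (2007).
\bibitem{KM} S. Krsti\'c, J. McCool, Presenting $GL_n(k\langle T\rangle)$, {\em J. Pure Appl. Algebra} 141 (1999).
\bibitem{Q1} D. Quillen, Higher algebraic $K$-theory I, Lecture Notes in Math. 341, Springer, 1973.
\bibitem{Q2} D. Quillen, Finite generation of the groups $K_i$ of rings of algebraic integers, Lecture Notes in Math. 341, Springer, 1973.
\bibitem{RS} U. Rehmann, C. Soul\'e, Finitely presented groups of matrices, Lecture Notes in Math. 551, Springer, 1976.
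\bibitem{Sus} A. A. Suslin, Excision in integer algebraic $K$-theory, {\em Trudy Mat. Inst. Steklov.} 208 (1995).
\bibitem{SW} A. A. Suslin, M. Wodzicki, Excision in algebraic $K$-theory, {\em Ann. of Math.} 136 (1992).
\bibitem{Tits} J. Tits, Syst\`emes g\'en\'erateurs de groupes de congruence, {\em C. R. Acad. Sci. Paris S\'er. A} 283 (1976).
\bibitem{Vas} L. N. Vaserstein, On the stabilization of the general linear group over a ring, {\em Mat. Sb.} 79 (1969).
\end{thebibliography}

\end{document}
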